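# Cyclic codes of rate tending to one and distance $n/(\log n)^{o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is an old open question whether linear cyclic codes over a fixed finite field can have positive rate and positive relative distance. At fixed rate, BCH codes have relative distance of order $1/\log n$. In 1974 Berlekamp and Justesen obtained $1/\sqrt{\log n}$, assuming an Artin-type conjecture. We prove unconditionally that over every finite field there are cyclic codes with rate tending to $1$ and relative distance $(\log n)^{-o(1)}$. We also show that duadic codes, self-dual binary cyclic codes and self-dual negacyclic codes can have distance at least $cn/(\log n\log\log n)$. Earlier bounds for these classes were of order $\sqrt n$.

## 1. Introduction

Duadic and polyadic codes, including the constacyclic ones whose existence was determined by Chen, Dinh, Fan and Ling [6], are studied in the hope of combining cyclic structure with large rate and large distance. The underlying question goes back to the 1960s (see [14, Problem 9.2] and [9]):

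> How large can the minimum distance $d$ of a linear cyclic code of length $n\to\infty$ be, over a fixed field and at a fixed positive rate? Can it be linear in $n$?

### Previous results

The best lower bounds that I know of are the following.

* Long primitive BCH codes of fixed rate have $d$ of order $n/\log n$ (Berlekamp [1]). Recent rate-$1/2$ constructions, such as the negacyclic codes of [8], have bounds of the same order.
* Berlekamp and Justesen [2] concatenated quadratic residue codes with MDS codes. They obtained binary cyclic codes of any rate below $1/2$ with $d\ge cn/\sqrt{\log n}$. Their family is infinite if there are infinitely many primes $p$ with $\operatorname{ord}_p(2)=(p-1)/2$, which is not known.
* For duadic codes and for self-dual cyclic and negacyclic codes, the bounds are of order $\sqrt n$. See Leon, Masley and Pless [13], Chen and Ding [7], and Wang, Song, Zheng, Chen and Ding [16]. The last paper exceeds $\sqrt n$ by a constant factor. Heng and Hu [11] give binary cyclic codes of rate about $1/2$ with $d\cdot d^\perp$ at least about $2n$.

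Negative results for special lengths, and a conditional positive result, are discussed by Evra, Kowalski and Lubotzky [9]. The good *additive* cyclic codes of [15] are only required to be linear over a subfield.

### New results

**Theorem 1.** Let $q$ be a prime power and let $\varepsilon>0$. For infinitely many $n$ coprime to $q$ there is a linear cyclic code of length $n$ over $\mathbb F_q$ with
$$\text{dimension}\ \ge(1-\varepsilon)n\qquad\text{and}\qquad d\ \ge\ \frac{n}{(\ln n)^{\varepsilon}} .$$

Letting $\varepsilon\to0$ slowly gives rate $1-o(1)$ and $d\ge n/(\log n)^{o(1)}$. In particular, no upper bound $d=O(n/(\log n)^c)$ with $c>0$ holds for cyclic codes at any rate below $1$.

**Theorem 2.** Each of the following classes contains an infinite family with $d\ge c\,n/(\ln n\,\ln\ln n)$, where $c>0$ depends only on the field:

* binary duadic codes;
* self-dual binary cyclic codes;
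* self-dual negacyclic codes over any given finite field of odd order.

Theorem 2 follows from a bound that applies whenever Type I polyadic constacyclic codes exist (Theorem 7.1). Its proof is short and independent of the rest of the paper.

Theorem 1 does not decide whether $d$ can be linear in $n$. Both theorems are existence results proved with random choices.

### Outline of the proof of Theorem 1

Let $h$ be the size of the $q$-cyclotomic cosets of a cyclic code. As in [2], concatenation with an MDS code raises the length to $e^{\Omega(h)}$ at the cost of a constant factor in relative distance. The BCH bound gives relative distance about $1/h$, and the square-root bound gives $h^{-1/2}$. We need $h^{-\varepsilon}$.

We take $K$ codes whose coset sizes are pairwise coprime and close to $Y$. Their product has $h\approx Y^K$, and its relative distance is the product of the $K$ relative distances. We show that deleting a small random set of cosets at each multiplication raises the relative distance to $Y^{-18}$, with an exponent independent of $K$.

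Two ingredients make this work. The first is an uncertainty principle for subspaces (Section 3). The second is a family of codes in which every sparse word involves very many cosets (Section 4).

## 2. Notation and standard facts

Fix $q$, and let $F$ be an algebraic closure of $\mathbb F_q$. Our groups have the form $G=\prod_i\mathbb Z_{n_i}$, with the $n_i$ pairwise coprime and coprime to $q$. Such a group is cyclic.

Fix primitive $n_i$-th roots of unity $\zeta_i\in F$, and put $\chi_a(x)=\prod_i\zeta_i^{a_ix_i}$ for $a,x\in G$. Every $y\in F^G$ has a unique expansion $y=\sum_a\hat y(a)\chi_a$. Its *spectrum* is $\{a:\hat y(a)\neq0\}$. For $S\subseteq G$ put
$$e_Sy=\sum_{a\in S}\hat y(a)\chi_a .$$

An *orbit* means an orbit of multiplication by $q$, that is, a $q$-cyclotomic coset. The spectrum of an $\mathbb F_q$-valued function is a union of orbits, which we call its orbits.

If $S$ is a union of orbits, then $e_S$ preserves $\mathbb F_q^G$, and $C(S)=e_S\mathbb F_q^G$ is a cyclic code of dimension $|S|$.

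For $W\subseteq G$, let $\mu(W)=|W|/|G|$ be its density, and let $F^W$ be the space of functions vanishing outside $W$. Put $\mu(y)=\mu(\operatorname{supp}y)$. The relative distance of a code is $\delta(C)=\min_{0\ne y\in C}\mu(y)$.

**(F1) BCH bound.** If the spectrum of a nonzero $y\in F^{\mathbb Z_N}$ misses $t$ consecutive terms of a progression whose difference is coprime to $N$, then $y$ has weight greater than $t$.

**(F2)** If $\ell>4^s$ is prime and $0\neq y\in F^{\mathbb Z_\ell}$ has at most $s$ frequencies, then $\mu(y)\ge1/2$.

This is the usual pigeonhole argument for sparse polynomials (cf. [4, 5]). There is $u\neq0$ such that every frequency $a$ has $ua$ congruent to an integer in $(-\ell/4,\ell/4)$. So $y(ux)$ is a nonzero Laurent polynomial in $\zeta^x$ with exponents in that interval, and it has fewer than $\ell/2$ zeros.

**(F3)** If $M\subseteq F^G$ is a translation-invariant subspace, then $\dim(M\cap F^W)\le\mu(W)\dim M$.

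Indeed, every translate of an information set of $M$ is an information set, and some translate has at most $\mu(W)\dim M$ points in $W$.

## 3. An uncertainty principle for subspaces

Suppose that a subspace is invariant only under the projections onto blocks of $r$ frequencies. Then (F3) holds with an extra factor $r$. The next lemma removes this factor when the length is a large prime. The ordering in its proof is the kind used for descent bases by Garsia and Stanton [10].

**Lemma 3.1.** Let $r$ be a prime and $0<\eta<1$. The following holds for every prime $\ell\nmid q$ that is large enough in terms of $r$ and $\eta$. Let $H\le\mathbb Z_\ell^*$ have order $r$. Let $M\subseteq F^{\mathbb Z_\ell}$ be a subspace with $e_PM\subseteq M$ for every $H$-orbit $P$. If $w=\mu(W)<1/2$, then
$$\dim(M\cap F^W)\le(w+4\eta)\dim M .$$

*Proof.* Put $V=M\cap F^W$ and $m=\dim M$. Let $\widetilde M$ be the span of all characters occurring in elements of $M$. It is translation-invariant and contains $M$. Since $M=\bigoplus_Pe_PM$, we have $\dim\widetilde M\le rm$. Set
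$$J=\lceil 2^rr/\eta^3\rceil,\qquad Q=\lceil r/\eta\rceil,\qquad m_0=(rQJ+1)^r/\eta .$$
If $m\le m_0$ and $\ell>4^{rm_0}$, then $V=0$ by (F2). So assume $m>m_0$.

**Step 1: choice of a direction.** Write $H=\{h_1,\dots,h_r\}$, and put $c_I=\sum_{i\in I}h_i$ for $I\subseteq[r]$. Then $c_{[r]}=0$.

For nonempty proper $I$ we have $c_I\ne0$ when $\ell$ is large. To see this, write $c_I=f(g)$, where $g$ generates $H$ and $f$ is a $0/1$ polynomial of degree less than $r$. Here $f$ is neither $0$ nor the cyclotomic polynomial $\Phi_r$. As $\Phi_r$ is irreducible over $\mathbb Q$, the resultant of $f$ and $\Phi_r$ is a nonzero integer bounded in terms of $r$. If $c_I=0$, then $\ell$ divides this resultant.

Call $x$ *bad for $v$* if more than $(w+\eta)J$ of the terms $x,x+v,\dots,x+(J-1)v$ lie in $W$. For uniform $(x,v)\in\mathbb Z_\ell^2$ these terms are uniform and pairwise independent, provided $\ell>J$. By Chebyshev's inequality, $x$ is bad for $v$ with probability at most $1/(4\eta^2J)$. Conditioning on $v\neq0$ at most doubles this bound.

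By averaging, we can fix $u\neq0$ such that the set
$$\mathrm{Bad}=\{x:\ x\text{ is bad for }c_Iu\text{ for some nonempty proper }I\}$$
has density at most $2^r/(\eta^2J)\le\eta/r$.

**Step 2: an ordering of $\mathbb N^r$**, where $\mathbb N=\{0,1,2,\dots\}$. For $z\in\mathbb N^r$, let $\pi_z$ be the permutation listing the coordinates in nonincreasing order, with ties broken by index. Put $z_i^*=z_{\pi_z(i)}$. For $1\le i<r$ define the *gaps* and *top sets*
$$g_i(z)=z^*_i-z^*_{i+1},\qquad I_i(z)=\{\pi_z(1),\dots,\pi_z(i)\}.$$

Fix reals $\alpha_1>\dots>\alpha_r>0$ that are linearly independent over $\mathbb Q$, and put
$$\operatorname{ht}(z)=\sum_i\alpha_iz^*_i=\max_\pi\sum_i\alpha_iz_{\pi(i)} .$$
The maximum is attained exactly at the permutations that sort $z$ into nonincreasing order. The height is subadditive, and it determines $z^*$.

Order $\mathbb N^r$ by height, breaking ties by comparing $\pi_z$ in some fixed order on permutations. This is a well-ordering $\prec$.

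*Claim.* Let $g_i(z)\ge1$, $I=I_i(z)$ and $j\ge1$. If $z'\preceq z$ and $|I'|=i$, then
$$z'+j\mathbf 1_{I'}\preceq z+j\mathbf 1_I,\tag{1}$$
with equality only if $z'=z$ and $I'=I$.

To prove this, put $\sigma=\alpha_1+\dots+\alpha_i$. Then
$$\operatorname{ht}(z'+j\mathbf 1_{I'})\le\operatorname{ht}(z')+j\sigma\le\operatorname{ht}(z)+j\sigma=\operatorname{ht}(z+j\mathbf 1_I).$$
We are done unless both inequalities are equalities. In that case $z'^*=z^*$, so $g_i(z')\geq1$. Also one permutation sorts both $z'$ and $\mathbf 1_{I'}$, so $I'=I_i(z')$. Widening a positive gap does not change the sorting permutation. Hence the two sides of (1) compare exactly as $z'$ and $z$ do. This proves the claim.

**Step 3: leading positions.** For $x_0\in\mathbb Z_\ell$ define the surjection
$$p:\mathbb N^r\to\mathbb Z_\ell,\qquad p(z)=x_0+u\sum_iz_ih_i .$$
The *leading position* of $y\ne0$ is the $\prec$-least $z$ with $y(p(z))\neq0$. For a subspace $X$, let $\Lambda(X)$ be the set of leading positions of its nonzero elements. Gaussian elimination gives $|\Lambda(X)|=\dim X$. Clearly $\Lambda(V)\subseteq\Lambda(M)\subseteq\Lambda(\widetilde M)$.

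Since $\widetilde M$ is translation-invariant, $\Lambda(\widetilde M)$ does not depend on $x_0$. By averaging over $x_0$, we can fix $x_0$ so that the following holds.

(a) At most $(\eta/r)\,rm=\eta m$ elements $z\in\Lambda(\widetilde M)$ have $p(z)\in\mathrm{Bad}$.

We need three more properties.

(b) If $z\in\Lambda(V)$, then $p(z)\in W$. This is immediate.

(c) Every leading position has a zero coordinate. Otherwise $z-\mathbf 1_{[r]}$ would precede $z$ and have the same image under $p$.

(d) If $z\in\Lambda(M)$ and $1\le j<g_i(z)$, then $z^-=z-j\mathbf 1_{I_i(z)}$ lies in $\Lambda(M)$.

For (d), consider the operator
$$(Ay)(x)=\sum_{|I'|=i}y(x+jc_{I'}u).$$
It multiplies $\chi_a$ by $\sum_{|I'|=i}\zeta^{ajc_{I'}u}$. Multiplication by an element of $H$ permutes the $i$-subsets of $H$, so this scalar depends only on the $H$-orbit of $a$. Thus $A$ is a linear combination of the $e_P$, and $AM\subseteq M$.

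Let $y\in M$ have leading position $z$. Then
$$(Ay)(p(z'))=\sum_{|I'|=i}y\big(p(z'+j\mathbf 1_{I'})\big).$$
By the claim applied to $z^-$, this sum is $0$ for $z'\prec z^-$, and it equals $y(p(z))\ne0$ for $z'=z^-$. So $Ay$ has leading position $z^-$, which proves (d).

**Step 4: counting.** The $Q$ intervals $(T,T+J]$, for $T=J,2J,\dots,QJ$, are disjoint, and each $z$ has fewer than $r$ gaps. So we can fix one such $T$ for which at most $rm/Q\le\eta m$ elements of $\Lambda(V)$ have a gap in $(T,T+J]$.

Remove from $\Lambda(V)$:

* the elements with a gap in $(T,T+J]$;
* the elements with $p(z)\in\mathrm{Bad}$;
* the elements with all gaps at most $T$.

By (c), there are at most $(rQJ+1)^r<\eta m$ elements of the third kind. Together with (a), this shows that the remaining set $\Lambda_0$ satisfies
$$|\Lambda_0|\ge\dim V-3\eta m .$$

For $z\in\Lambda_0$, let $i$ be the first index with $g_i(z)>T$, and put $I=I_i(z)$. Then $g_i(z)>T+J$. By (d), the rule $(z,j)\mapsto z'=z-j\mathbf 1_I$ defines a map
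$$\Lambda_0\times\{1,\dots,J\}\to\Lambda(M).$$
The image $z'$ determines $i$, as the first index with $g_i(z')>T$. It therefore determines $I=I_i(z')$.

So the preimages of $z'$ have the form $(z'+j\mathbf 1_I,\,j)$. If there are any, let $(z,j)$ be the one with least $j$. By (b), the preimages correspond to distinct terms of
$$p(z),\ p(z)+c_Iu,\ \dots,\ p(z)+(J-1)c_Iu$$
that lie in $W$. Since $p(z)\notin\mathrm{Bad}$, there are at most $(w+\eta)J$ of them.

Hence $J|\Lambda_0|\le(w+\eta)Jm$, and $\dim V\le(w+4\eta)m$. ∎

**Corollary 3.2.** For every prime $r$ there is $\ell_0(r)$ with the following property. For every prime $\ell\nmid q$, all $H$ and $M$ as in Lemma 3.1, and every $W\subseteq\mathbb Z_\ell$,
$$\dim(M\cap F^W)\le\gamma\sqrt{\mu(W)}\,\dim M ,$$
where $\gamma=2$ if $\ell\ge\ell_0(r)$ and $\gamma=r$ otherwise.

*Proof.* Put $w=\mu(W)$. Applying (F3) to $\widetilde M$ gives the bound $rw\dim M$ for every $\ell$. This settles small $\ell$, and also the range $w\le r^{-2}$. For $r^{-2}\le w<1/4$, use Lemma 3.1 with $\eta=1/(4r)$ and note that $w+1/r\le2\sqrt w$. For $w\ge1/4$ there is nothing to prove. ∎

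Let $\mathcal R$ be a finite set of primes. A sequence $\ell_1,\dots,\ell_k$ of distinct primes not dividing $q$ is an *$\mathcal R$-chain* if every ratio
$$r_j=\operatorname{ord}_{\ell_1\cdots\ell_j}(q)\big/\operatorname{ord}_{\ell_1\cdots\ell_{j-1}}(q)$$
lies in $\mathcal R$, where $\operatorname{ord}_1(q)=1$. For a chain put $G=\prod_j\mathbb Z_{\ell_j}$ and $U=\prod_j\mathbb Z_{\ell_j}^*$.

Every orbit in $U$ has size $\operatorname{ord}_{|G|}(q)$. The powers of $q$ that fix a given $b\in\prod_{i<j}\mathbb Z_{\ell_i}^*$ act on $\mathbb Z_{\ell_j}$ as a group $H_j$ of order $r_j$.

**Proposition 3.3.** There is a constant $C_{\mathcal R}$ with the following property. For every $\mathcal R$-chain of length $k$, and every $\mathbb F_q$-subspace $X\subseteq C(U)$ whose elements vanish outside $W\subseteq G$,
$$\dim X\le C_{\mathcal R}\,3^k\,\mu(W)^{1/4}\sum_{\text{orbits }O}\dim e_OX .$$

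*Proof.* Call an $F$-subspace $M\subseteq e_UF^G$ *stable* if $e_OM\subseteq M$ for every orbit $O$. Let $\gamma_j$ be the constant of Corollary 3.2 for $r_j$ and $\ell_j$, and put $\Gamma_k=\prod_{j\le k}2\sqrt{\gamma_j}$. We prove by induction on $k$ that every stable $M$ satisfies
$$\dim(M\cap F^W)\le\Gamma_k\,\mu(W)^{1/4}\dim M.\tag{2}$$

This suffices. We have $2\sqrt2<3$, and only boundedly many of the distinct primes $\ell_j$ lie below $\max_{r\in\mathcal R}\ell_0(r)$. So $\Gamma_k\le C_{\mathcal R}3^k$, and we apply (2) to the $F$-span of $\bigoplus_Oe_OX$.

The case $k=0$ is trivial. For $k\geq 1$ write $G=G'\times\mathbb Z_\ell$ with $\ell=\ell_k$.

*Cylinders.* We first show that for $Z\subseteq\mathbb Z_\ell$,
$$\dim(M\cap F^{G'\times Z})\le\gamma_k\sqrt{\mu(Z)}\,\dim M.\tag{3}$$
Write $y=\sum_b\chi_b\otimes y_b$, where $b$ runs over the units of $G'$ and $y_b\in F^{\mathbb Z_\ell}$. Order the $b$ arbitrarily and put
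$$M_b=\{y_b:\ y\in M,\ y_{b'}=0\text{ for all }b'<b\}.$$
Then $\sum_b\dim M_b=\dim M$. The same filtration shows that the left side of (3) is at most $\sum_b\dim(M_b\cap F^Z)$.

The orbit $O$ of $(b,c)$ meets $\{b\}\times\mathbb Z_\ell$ in $\{b\}\times H_kc$. So $(e_Oy)_b=e_{H_kc}\,y_b$. Also $e_O$ preserves each condition $y_{b'}=0$. Thus Corollary 3.2 applies to every $M_b$, and summing gives (3).

*General sets.* Put $\beta=\mu(W)$. For $x\in\mathbb Z_\ell$, let $W_x\subseteq G'$ be the fibre of $W$ over $x$, and put $w_x=\mu(W_x)$. Order $\mathbb Z_\ell$ so that $w_x$ is nondecreasing, and put
$$L_x=\{y(\cdot,x):\ y\in M,\ y(\cdot,x')=0\text{ for all }x'<x\}.$$
Each $L_x$ is stable on $G'$. Indeed, for an orbit $O'$ of $G'$, the operator $e_{O'\times\mathbb Z_\ell}$ preserves $M$ and acts as $e_{O'}$ on each fibre. By induction,
$$\dim(M\cap F^W)\le\sum_x\dim(L_x\cap F^{W_x})\le\Gamma_{k-1}\sum_xw_x^{1/4}\dim L_x .$$

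For $s>0$, the set $Z_s=\{x:w_x>s^4\}$ is a final segment of density at most $\beta/s^4$. By (3),
$$\sum_{x\in Z_s}\dim L_x=\dim(M\cap F^{G'\times Z_s})\le\min\{1,\gamma_k\sqrt\beta/s^2\}\dim M .$$
Integrating over $s\in(0,\infty)$ gives
$$\sum_xw_x^{1/4}\dim L_x\le2\sqrt{\gamma_k}\,\beta^{1/4}\dim M,$$
which proves (2). ∎

## 4. Codes whose sparse words have many orbits

Zsigmondy's theorem [3, 17] says that for integers $q\ge2$ and $t\ge3$ with $(q,t)\neq(2,6)$, some prime $\ell$ has $\operatorname{ord}_\ell(q)=t$.

Let $r$ be an odd prime. For each $j\ge1$ fix a prime $\ell_{r,j}$ modulo which $q$ has order $r^j$. Then $\ell_{r,j}>r^j$, and $\ell_{r,1},\dots,\ell_{r,k}$ is an $\{r\}$-chain. Let $G_{r,k}$ be its group and $U$ its set of units.

**Proposition 4.1.** For every $k\geq1$ there is a cyclic code $B_{r,k}\subseteq C(U)$ on $G_{r,k}$, of rate at least $1-10(\ln r)/r$, with the following properties.

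1. $\delta(B_{r,k})\ge r^{-3k}$.
2. For every integer $D\ge1$ there is $c(r,D)>0$, independent of $k$, such that every nonzero word $y$ with $t$ orbits satisfies
$$\mu(y)\ge c(r,D)\,4^{-k}\,t^{-1/D}.$$

*Proof.* **The code.** Write $\ell_j=\ell_{r,j}$. For each $j$ choose a representative of each orbit in $\prod_{i<j}\mathbb Z_{\ell_i}^*$. Let $[x]\in\{1,\dots,\ell_j-1\}$ denote the residue of $x\in\mathbb Z_{\ell_j}^*$. For $a\in U$ put
$$\theta_j(a)=\min\big\{[q^ia_j]/\ell_j:\ q^i(a_1,\dots,a_{j-1})\text{ is a chosen representative}\big\}.$$
This depends only on $a_1,\dots,a_j$, and it is constant on orbits. Define
$$\varphi(a)=\prod_{j:\ \theta_j(a)<r^{-2}}\theta_j(a),\qquad S=\{a\in U:\varphi(a)\ge2^{-k}\},\qquad B_{r,k}=C(S).$$

**Rate.** Let $a$ be uniform in $U$. Given $a_1,\dots,a_{j-1}$, the minimum defining $\theta_j$ is over $r$ uniformly distributed nonzero residues. So $\Pr[\theta_j<\theta]\le2r\theta$ for all $\theta>0$. Therefore
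$$\mathbb E\ln\frac1{\varphi(a)}\le k\int_0^\infty2r\min\{r^{-2},e^{-s}\}\,ds=k\,\frac{4\ln r+2}r .$$
Also $\mu(U)\ge1-\sum_jr^{-j}$. By Markov's inequality the rate is at least
$$1-\frac1{r-1}-\frac{4\ln r+2}{r\ln2}\ge1-\frac{10\ln r}r .$$

**Weights.** Let $0\neq y\in B_{r,k}$ have $t$ orbits. For a prefix $b=(a_1,\dots,a_{j-1})$, let $y_b$ be the coefficient of $\chi_b$ when $y$ is expanded in its first $j-1$ variables. It is a function of the remaining variables. Call $c\in\mathbb Z_{\ell_j}$ a *child* of $b$ if $y_{(b,c)}\neq0$. The set of children is $H_j$-invariant.

Suppose that every nonzero function on $\mathbb Z_{\ell_j}$ whose spectrum consists of children of $b$ has density at least $\rho$. Then for every child $c$,
$$\mu(y_b)\ge\rho\,\mu(y_{(b,c)}).\tag{4}$$
This holds because $y_b(\cdot,x')$ is such a function whenever $y_{(b,c)}(x')\ne0$.

By (F1), we may always take $\rho=\min_c\theta_j(b,c)$, the minimum being over children. Indeed, multiplication by a single power of $q$ moves all the children to residues at least $\rho\ell_j$.

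Let $t(b)$ be the number of orbits of $y$ that contain an element with prefix $b$. If $(b,c)$ and $(b,c')$ are prefixes of elements of the same orbit, then $c'\in H_jc$.

Starting from the empty prefix, descend through children by the following rule.

* **Case 1: some child has $\theta_j<r^{-2}$.** Choose a child with least $\theta_j$, and take $\rho=\theta_j$.
* **Case 2: Case 1 fails, and the children form more than $r^{2D}$ classes modulo $H_j$.** Choose a child with $t(b,c)\le t(b)/r^{2D}$, and take $\rho=r^{-2}$.
* **Case 3: otherwise.** There are at most $r^{2D+1}$ children. Choose any of them. If $\ell_j>4^{r^{2D+1}}$, take $\rho=1/2$, using (F2). For the other $j$, whose number is bounded in terms of $r$ and $D$, take $\rho=r^{-2}$.

The descent ends at some $a\in S$. By (4), $\mu(y)$ is at least the product of the $k$ values of $\rho$.

The Case 1 steps contribute exactly $\varphi(a)\ge2^{-k}$. Every other step contributes at least $r^{-2}$. This gives part 1.

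If there are $\nu$ steps in Case 2, then $r^{2D\nu}\le t$, so together they contribute $r^{-2\nu}\geq t^{-1/D}$. The Case 3 steps contribute at least $c(r,D)2^{-k}$. This gives part 2. ∎

## 5. Expurgating a product code

Let $G_1$ and $G_2$ be nontrivial and of coprime orders. Suppose that the numbers $h_i=\operatorname{ord}_{|G_i|}(q)$ are also coprime. Put $G=G_1\times G_2$, $n=|G|$ and $h=h_1h_2$. The orbits of $G$ are then the products $O_1\times O_2$ of orbits, and each has at most $h$ elements.

Let $A=C(S_1)$ and $B=C(S_2)$ be nonzero cyclic codes on $G_1$ and $G_2$. Their product is $A\otimes B=C(S_1\times S_2)$. For $y\in A\otimes B$, the *columns* $y(\cdot,x_2)$ lie in $A$ and the *rows* $y(x_1,\cdot)$ lie in $B$.

**Proposition 5.1.** Let $\tau,\beta_1,\beta_2\in(0,1)$, and put
$$\kappa=\frac{2\ln n}{\tau},\qquad t_0=\frac{16qh^2\ln n}{\tau} .$$
Assume the following two conditions.

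**(E)** Every subspace $X\subseteq A\otimes B$ supported on a set of density at most $\beta_1$ satisfies $\sum_O\dim e_OX\ge\kappa\dim X$.

**(U)** Every nonzero word of $B$ of density less than $\beta_2$ has at least $t_0$ orbits.

Then $A\otimes B$ has a cyclic subcode $C$ with
$$\operatorname{rate}(C)\ge\operatorname{rate}(A)\operatorname{rate}(B)-4\tau,\qquad\delta(C)\ge\min\{\beta_1\delta(B),\ \beta_2\delta(A)\}.$$

*Proof.* Call a nonzero $y\in A\otimes B$ *light* if $\mu(y)$ is less than this minimum.

**Step 1: structure of light words.** Let $y$ be light. Let $W_1\subseteq G_1$ index its nonzero rows, and let $W_2\subseteq G_2$ index its nonzero columns. Then $\mu(y)\ge\mu(W_1)\delta(B)$ and $\mu(y)\ge\mu(W_2)\delta(A)$. So $\mu(W_1)<\beta_1$ and $\mu(W_2)<\beta_2$.

Let $\Sigma\subseteq G_1$ be the projection of the spectrum of $y$, and let $T\geq1$ be the number of orbits in $\Sigma$. For each orbit $O_1\subseteq\Sigma$, the word $e_{O_1\times G_2}y$ is nonzero and supported on $G_1\times W_2$. Applying (U) to one of its nonzero rows shows that $y$ has at least $t_0$ orbits of the form $O_1\times O_2$. Hence
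$$y\text{ has at least }t_0T\text{ orbits.}\tag{5}$$

We now count the possibilities for $W_1$. The columns of $y$ lie in $C(\Sigma)$, which has dimension at most $hT$. Consider the evaluation functionals on $C(\Sigma)$ at the points outside $W_1$, and choose at most $hT$ of them that span the rest.

A point lies outside $W_1$ exactly when its functional lies in this span, since every functional in the span kills all columns of $y$. So $W_1$ is determined by $\Sigma$ together with at most $hT$ points.

Let $\mathcal W_T$ be the family of sets $W_1$ arising from light words with a given value of $T$. We have shown that
$$|\mathcal W_T|\le n^T(n+1)^{hT}\le n^{3hT}.\tag{6}$$

**Step 2: random deletion.** Give the orbits in $S_1\times S_2$ independent exponential lifetimes of mean $1$. Let $C_s$ be the cyclic code formed by the orbits alive at time $s$, and take $C=C_{2\tau}$. The expected loss of rate is at most $2\tau$. So with probability at least $1/2$ the loss is at most $4\tau$.

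Fix $T$ and $W\in\mathcal W_T$. Let $X_s$ be the subspace of $C_s$ supported on $W\times G_2$, and put $Z_s=\dim X_s$. When an orbit $O$ dies, $X_s$ is replaced by $X_s\cap\ker e_O$. Thus $Z_s$ drops by $d_O=\dim e_OX_s\in[0,h]$. Dead orbits have $d_O=0$, and (E) gives $\sum_Od_O\ge\kappa Z_s$.

Put $\Psi(s)=\mathbb E\,e^{Z_s/h}$. We use the inequality $1-e^{-x}\ge x/2$ on $[0,1]$, and then Jensen's inequality for $x\ln x$:
$$\Psi'(s)=-\mathbb E\Big[e^{Z_s/h}\sum_O\big(1-e^{-d_O/h}\big)\Big]\le-\frac\kappa2\,\mathbb E\Big[\frac{Z_s}h\,e^{Z_s/h}\Big]\le-\frac\kappa2\,\Psi(s)\ln\Psi(s).$$
Since $\ln\Psi(0)\le n$, it follows that $\ln\Psi(\tau)\le ne^{-\kappa\tau/2}=1$. Put $\Delta=\tau t_0T/(2q)$. Markov's inequality gives
$$\Pr[Z_\tau\ge\Delta]\le e^{1-\Delta/h}.$$

Now condition on an outcome of $C_\tau$ with $Z_\tau<\Delta$. Then $X_\tau$ has at most $q^\Delta\le e^{\tau t_0T/2}$ words. Each of them that has at least $t_0T$ orbits survives to time $2\tau$ with probability at most $e^{-\tau t_0T}$.

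So the probability that $X_{2\tau}$ contains a word with at least $t_0T$ orbits is at most
$$e^{1-\Delta/h}+e^{-\tau t_0T/2}\le4e^{-\Delta/h}=4n^{-8hT}.$$

**Step 3: union bound.** By (5) and (6), the probability that $C$ contains a light word is at most
$$\sum_{T\ge1}4n^{-5hT}\le\frac4{31}<\frac12 .$$
Hence some outcome has both the required rate and the required distance. ∎

## 6. Proof of Theorem 1

We may assume $\varepsilon<1$. Fix an integer $K>18/\varepsilon$ and put $\tau=K^{-2}$. Fix distinct primes $r_1,\dots,r_K\ge4^K$ with $10(\ln r_i)/r_i\le\tau$. The parameter $Y$ will tend to infinity, and all implied constants may depend on $q$, $K$ and the $r_i$.

Put
$$k_i=\lfloor\log_{r_i}Y\rfloor,\qquad h_i=r_i^{k_i},\qquad G_i=G_{r_i,k_i},\qquad B_i=B_{r_i,k_i}.$$
These choices have the following properties.

* $Y/r_i<h_i\le Y$ and $4^{k_i}\le Y^{1/K}$.
* $|G_i|$ divides $q^{h_i}-1$, so $\ln|G_i|=O(Y)$.
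* $B_i$ has rate at least $1-\tau$, and $\delta(B_i)\ge Y^{-3}$.
* The primes $\ell_{r_i,j}$ are distinct, since $q$ has a different order modulo each. Listed tower by tower, they form an $\{r_1,\dots,r_K\}$-chain, because the $h_i$ are pairwise coprime.

### The inner code

Put $A_1=B_1$. For $2\le i\le K$, obtain $A_i\subseteq A_{i-1}\otimes B_i$ from Proposition 5.1, with
$$\beta_1=Y^{-12},\qquad\beta_2=Y^{-3/K}.$$
We check the hypotheses for large $Y$. In each application $\kappa=O(Y)$ and $t_0=O(Y^{2K+1})$, so $t_0\le Y^{3K}$.

*Hypothesis (E).* The spectrum of $A_{i-1}\otimes B_i$ consists of units, and $3^{k_1+\dots+k_i}\le Y$. By Proposition 3.3, a subspace $X$ supported on a set of density at most $\beta_1$ satisfies
$$\dim X\le O(Y\cdot Y^{-3})\sum_O\dim e_OX .$$
Since $\kappa=O(Y)$, this gives (E).

*Hypothesis (U).* Apply Proposition 4.1(2) with $D=3K^2$. A nonzero word of $B_i$ with fewer than $t_0$ orbits has density at least
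$$c(r_i,D)\,Y^{-1/K}\,Y^{-1/K}\ge\beta_2 .$$

Thus $\delta(A_i)\ge\min\{Y^{-15},\,Y^{-3/K}\delta(A_{i-1})\}$. By induction $\delta(A_i)\ge Y^{-15-3i/K}$. Each step loses at most $5\tau$ in rate. Therefore $A_K=C(S)$, on $G=G_1\times\dots\times G_K$, satisfies
$$\operatorname{rate}(A_K)\ge1-5/K,\qquad\delta(A_K)\ge Y^{-18}.\tag{7}$$
All orbits in $S$ have size $h=h_1\cdots h_K=\Theta(Y^K)$.

### The outer code

This step is the concatenation of [2], applied to each minimal ideal of $A_K$.

Let $N$ be the largest divisor of $q^h-1$ coprime to $|G|$. Each prime $\ell$ dividing $|G_i|$ is odd and divides $q^{h_i}-1$. Lifting the exponent gives
$$\nu_\ell(q^h-1)=\nu_\ell(q^{h_i}-1)+\nu_\ell(h/h_i).$$
Hence $(q^h-1)/N\le h\,q^{KY}$, and so $N\ge q^{h/2}$ for large $Y$.

Let $I=\{\lfloor N/K\rfloor,\dots,N-1\}\subseteq\mathbb Z_N$. Choose a set $S_0$ of representatives of the orbits in $S$, and put
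$$S'=\{(q^ja,\,q^jb):\ a\in S_0,\ b\in I,\ 0\le j<h\}\subseteq G\times\mathbb Z_N .$$
This is a union of orbits, because $q^h\equiv1\pmod N$. The orbit of each $a\in S_0$ has exactly $h$ elements, so the fibre of $S'$ over $q^ja$ is exactly $q^jI$.

Thus $C(S')$ is a cyclic code of length $n=|G|N$ and dimension $|S||I|$. Its rate is at least $1-6/K\geq1-\varepsilon$.

Let $y=\sum_{a\in S}\chi_a\otimes y_a$ be a nonzero codeword, and choose $a$ with $y_a\neq0$. By (F1), $\mu(y_a)>1/K$. For each $x$ with $y_a(x)\ne0$, the function $y(\cdot,x)$ is a nonzero word of $A_K$. By (7),
$$\mu(y)\ge Y^{-18}/K .$$

Finally, $\ln n\ge(h/2)\ln q=\Omega(Y^K)$. So the relative distance is $\Omega\big((\ln n)^{-18/K}\big)$, which exceeds $(\ln n)^{-\varepsilon}$ for large $Y$. The length $n$ tends to infinity with $Y$. ∎

## 7. Polyadic and self-dual codes

We use the setting of [6]. Let $\gcd(n,q)=1$, let $\lambda\in\mathbb F_q^*$ have order $r$, and put $\Omega=1+r\mathbb Z_{rn}$. Let $\omega$ be a primitive $rn$-th root of unity with $\omega^n=\lambda$.

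For a union $S\subseteq\Omega$ of $q$-cyclotomic cosets, the $\lambda$-constacyclic code with check polynomial $\prod_{a\in S}(X-\omega^a)$ consists of the $\mathbb F_q$-valued vectors
$$y_x=\sum_{a\in S}\hat y(a)\,\omega^{-ax},\qquad0\le x<n.\tag{8}$$
We call $S$ its set of nonzeros, and $\{a:\hat y(a)\ne0\}$ the spectrum of $y$.

Let $s\in\Omega\cap\mathbb Z_{rn}^*$ and $m\ge2$. Let $\Omega_\infty$ be either empty (the Type I case of [6]) or $\{0\}$ with $r=1$ (the classical cyclic case). An *$m$-adic splitting with multiplier $s$* is a partition of $\Omega\setminus\Omega_\infty$ into unions of $q$-cyclotomic cosets $\mathcal X_j$, $j\in\mathbb Z_m$, with $s\mathcal X_j=\mathcal X_{j+1}$.

**Theorem 7.1.** Suppose that an $m$-adic splitting with multiplier $s$ exists. Let $f\geq2$ be the order of the subgroup $\langle q,s\rangle$ of $\mathbb Z_{rn}^*$. Then there is such a splitting for which all $m$ codes with nonzeros $\mathcal X_j\cup\Omega_\infty$ satisfy
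$$d\ge c_q\,\frac n{f\ln f},$$
where $c_q>0$ depends only on $q$.

*Proof.* Start from any splitting $(\mathcal X_j)$. For each orbit $P$ of $\langle q,s\rangle$ on $\Omega\setminus\Omega_\infty$, choose $t_P\in\mathbb Z_m$ uniformly and independently. Put
$$\mathcal X'_j=\bigcup_P(\mathcal X_{j+t_P}\cap P).$$
This is again a splitting with multiplier $s$. Its $m$ codes are monomially equivalent, so we consider only $j=0$.

A set of $\sigma$ frequencies meets at least $(\sigma-1)/f$ of the orbits $P$. So it lies in $\mathcal X'_0\cup\Omega_\infty$ with probability at most $2^{-(\sigma-1)/f}$.

Put $\delta=c_q/(f\ln f)$. We count the spectra of size $\sigma$ of nonzero words of weight at most $\delta n$. Extend such a word to all $x\in\mathbb Z$ by (8). The support of the extended sequence has period $n$.

By Vandermonde, the sequence has no $\sigma$ consecutive zeros, so $\sigma\ge1/\delta$. By averaging, some window of $2\sigma$ consecutive terms has at most $2\delta\sigma$ nonzero entries.

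The contents of this window determine the spectrum. Indeed, shifting does not change the spectrum, and two sequences with $\sigma$ frequencies each that agree on $2\sigma$ consecutive terms are equal. So the number of these spectra is at most
$$\sum_{i\le2\delta\sigma}\binom{2\sigma}iq^i\le(3q/\delta)^{2\delta\sigma}\le2^{\sigma/(2f)} .$$
The last inequality holds for all $f\ge2$ once $c_q$ is small enough.

The probability that the code has a nonzero word of weight at most $\delta n$ is therefore at most
$$\sum_{\sigma\ge1/\delta}2\cdot2^{-\sigma/(2f)}\le8f\cdot2^{-(\ln f)/(2c_q)} .$$
This is less than $1$ for all $f\ge2$ if $c_q$ is small enough. ∎

*Proof of Theorem 2.* In all three cases we take $s=-1$ and $m=2$.

**Binary duadic codes.** Let $q=2$ and $n=2^k-1$, with $k\geq3$ odd. If $-a=2^ja$ in $\mathbb Z_n$, then iterating $k$ times gives $-a=a$, so $a=0$. Hence $-1$ pairs off the nonzero cosets, and a duadic splitting exists. Here $f\le2k$. Theorem 7.1 gives a duadic code of dimension $(n+1)/2$ with $d\ge cn/(k\ln k)$.

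**Self-dual binary cyclic codes.** Let $g$ generate the duadic code just obtained. Then $X^n+1=(X+1)gg^*$, where $g^*$ is the reciprocal of $g$. We use the standard doubling construction. The cyclic code of length $2n$ generated by $(X+1)g^2$ is self-dual, because its check polynomial $(X+1)g^{*2}$ is the reciprocal of its generator.

Write a codeword as $u(X^2)+Xv(X^2)$. It is divisible by $g(X)^2=g(X^2)$, so $g$ divides both $u$ and $v$. Hence the minimum distance is at least that of the duadic code.

**Self-dual negacyclic codes.** Let $q$ be odd, $\lambda=-1$ and $n=(q^k-1)/2$, with $k$ even. By [6, Corollary 5.8], a Type I duadic splitting with multiplier $-1$ exists whenever $n$ is even and $\nu_2(q+1)<\nu_2(2n)$, and the resulting codes are self-dual (this goes back to Blackford [12]). Both conditions hold here, and $f\le2k$. Theorem 7.1 gives $d\ge cn/(k\ln k)$.

In each case $k=\Theta(\ln n)$, which completes the proof. ∎
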